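\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{example}[subsubsection]{Example}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
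\newcommand{\cU}{\mathcal U}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sHom}{\mathcal H\!\mathit{om}}
\newcommand{\pD}{{}^p\!D}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\setcounter{tocdepth}{2}
\title[Locally soluble fibres over function fields]{On Serre's problem and the density of locally soluble fibres over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sieve gives an upper bound for the number of rational points of bounded height on projective space at which a Brauer class specializes to zero. Serre asked whether this bound is sharp. Loughran and Smeets conjectured that the corresponding bound for the everywhere locally soluble members of a family of varieties is sharp.

We answer Serre's question affirmatively over $\Fq(t)$, in every dimension and for ramification divisors of every degree, when the ramification is tame and the fixed number $q$ is large in terms of the degrees. In the same range we prove the conjecture of Loughran and Smeets, under a condition on constant fields which holds for abelian splitting fields and, for an arbitrary family, after a finite extension of $\Fq$.

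The proof rests on a vanishing theorem, in a linear range, for the cohomology of spaces of polynomial vectors. It is obtained by giving the vectors many common zeros and letting those zeros move.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation} Let $K$ be a global field and $\pi:X\to\PP^n$ a morphism from a smooth projective $K$-variety, with geometrically integral generic fibre. Let $N_{\rm loc}(\pi,B)$ be the number of $x\in\PP^n(K)$ of height at most $B$ whose fibre has a point over every completion of $K$. For a prime divisor $D$ of $\PP^n$, the Galois group of $K(D)$ permutes the geometric components of multiplicity one of the fibre over the generic point of $D$. Let $\delta_D(\pi)$ be the proportion of its elements which fix at least one of them, and put
$$\Delta(\pi)=\sum_D\bigl(1-\delta_D(\pi)\bigr).$$

\begin{conjecture}[Loughran and Smeets \cite{LS}]
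Suppose that some smooth fibre is everywhere locally soluble, and that the fibre over every point of codimension one has a component of multiplicity one. Then
$$N_{\rm loc}(\pi,B)\asymp \frac{B^{n+1}}{(\log B)^{\Delta(\pi)}}.$$
\end{conjecture}

The conjecture was formulated over number fields, where the upper bound and the case $\Delta(\pi)=0$ are proved in \cite{LS}. It extends a question of Serre \cite{Se} about conic bundles and, more generally, about the points at which finitely many Brauer classes vanish. The difficulty is the lower bound, for which one has to control \emph{all} the prime factors of the values of the discriminant.

Accordingly, the known cases have a discriminant of special shape. They include the families of plane conics treated by Hooley \cite{Ho1,Ho2}, Guo \cite{Gu} and Loughran, Rome and Sofos \cite{LRS}, conic bundles over $\PP^1$ with at most three singular geometric fibres (Sofos \cite{So1}), and families over $\PP^1_{\mathbb Q}$ whose non-split fibres lie over rational points (Loughran and Matthiesen \cite{LM}). Recently Sofos \cite{So2} solved Serre's problem when the number of variables is exponentially large in terms of the degrees. Over function fields the question was taken up by Loughran and Ortmann \cite{LOr}, who treat one family of conics over $\mathbb F_2(t)$.

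In this paper $K=\Fq(t)$, of characteristic $p$. We impose no relation between the dimension and the degrees, and no condition on the singularities of the discriminant. The field $\Fq$ has to be large, but it stays fixed while the height grows.

\subsection{Divisorial data} \label{ssdata} The following notion collects what we need to know about a family.

\begin{definition}
A \emph{datum} on $\PP^n_K$, $n\ge1$, consists of:
\begin{enumerate}
\item a product $F=F_1\cdots F_s$ of $s\ge1$ non-proportional irreducible forms, defining divisors $D_1,\dots,D_s$;
\item a form $\Theta$ of positive degree, prime to $F$, such that $\{F=0,\ \Theta\ne0\}$ is smooth over $K$;
\item for each $i$, a connected finite \'etale Galois cover $Y_i$ of $D_i^\circ=D_i\smallsetminus\{\Theta=0\}$, with group $\Gamma_i$.
\end{enumerate}
It is \emph{tame} if $p>\deg F+1$ and $p\nmid|\Gamma_i|$ for all $i$. It has \emph{complexity at most $c$} if $n,\deg F,\deg\Theta\le c$ and the pull-back of each $Y_i$ to the affine cone over $D_i^\circ$ is given by an equation $G_i(x,y)=0$, where $G_i\in K[x,y]$ is monic in $y$ and of total degree at most $c$.
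\end{definition}

Any geometrically reduced prime divisors, with any finite Galois extensions of their function fields, come from a datum of finite complexity. Notice that the complexity ignores the degrees in $t$ of the coefficients. Throughout, $q_0(c)$ denotes a sufficiently large number depending only on $c$.

\subsection{Specializations of Brauer classes} Let $\mathfrak B$ be a finite subgroup of $\Br K(\PP^n)$ of order prime to $p$. A datum is \emph{adapted} to $\mathfrak B$ if $\mathfrak B$ is unramified outside the $D_i$ and $K(Y_i)$ is the abelian extension of $K(D_i)$ cut out by the group of residues $\partial_{D_i}(\mathfrak B)$. Our first theorem answers Serre's question.

\begin{theorem}\label{Theorem1}
Suppose that $\mathfrak B$ has a tame adapted datum of complexity at most $c$, and that $q\ge q_0(c)$. If the set
$$\{x\in\PP^n(K)\ :\ F(x)\ne0,\ \ b(x)=0\text{ for all }b\in\mathfrak B\}$$
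is not empty, then the number of its points of height at most $B$ is
$$\asymp \frac{B^{n+1}}{(\log B)^{\Delta}},\qquad \Delta=\sum_D\Bigl(1-\frac1{|\partial_D(\mathfrak B)|}\Bigr),$$
as $B\to\infty$.
\end{theorem}

\begin{example}
Let $a,b\in K[x_0,\dots,x_n]$ be forms of even degree, with $ab$ squarefree and non-constant. Suppose that $p>\deg(ab)+1$ and that $q$ is large in terms of $n$ and $\deg(ab)$. If one smooth conic $Y^2-a(x)Z^2=b(x)T^2$ has a $K$-point, then $\asymp B^{n+1}(\log B)^{-\nu/2}$ of those with $H(x)\le B$ do. Here $\nu$ is the number of irreducible factors of $ab$ modulo which the other one of the two forms is not a square.
\end{example}

\subsection{Everywhere locally soluble fibres} For general families the groups $\Gamma_i$ need not be abelian. Let $\Gamma_i^0\subset\Gamma_i$ be the subgroup fixing the algebraic closure of $\Fq$ in $K(Y_i)$. We will need the condition
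\begin{equation}\label{C}
[\Gamma_i,\Gamma_i]=[\Gamma_i^0,\Gamma_i^0]\quad\text{for all }i. \tag{C}
\end{equation}
It holds if each $\Gamma_i$ is either abelian or equal to $\Gamma_i^0$.

Let $\pi$ be as above, and let $x_0\in\PP^n(K)$ be a point along whose fibre $\pi$ is smooth. A datum adapted to $(\pi,x_0)$ describes a discriminant of $\pi$ and the splitting fields of the components above it; the precise definition is in \S\ref{ssfibrations}.

\begin{theorem}\label{Theorem2}
Suppose that the fibre over $x_0$ is everywhere locally soluble, that every fibre over a point of codimension one has a component of multiplicity one, and that all such components are geometrically reduced. Suppose that $(\pi,x_0)$ has a tame adapted datum of complexity at most $c$ which satisfies \eqref{C}, and that $q\ge q_0(c)$. Then, as $B\to\infty$,
$$N_{\rm loc}(\pi,B)\asymp \frac{B^{n+1}}{(\log B)^{\Delta(\pi)}}.$$
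\end{theorem}

Under extensions of $\Fq$ a datum decomposes in only finitely many ways, so its complexity stays bounded, and $\Gamma_i=\Gamma_i^0$ after a suitable extension. Hence, without any hypothesis on $q$ and without \eqref{C}, every tame family as above satisfies the conjecture over $\mathbb F_{q^\nu}(t)$ for all sufficiently divisible $\nu$.

\begin{remark}
We do not obtain an asymptotic formula. We do not treat small $q$, wild ramification, or data which violate \eqref{C} over the given field of constants. The method says nothing about number fields.
\end{remark}

\subsection{Vanishing of cohomology} We count points at which each $F_i(x)$ is the product of a polynomial of small degree and of one large prime with trivial Frobenius. These already have the right order of magnitude. The use of prime values to produce locally soluble fibres goes back to Colliot-Th\'el\`ene and Sansuc \cite{CS}, who assumed Schinzel's hypothesis. Here the primes have to be produced. For fixed $q$, the closest results that we know are those of Sawin and Shusterman \cite{SS1,SS2} on twin primes and on prime values of quadratic polynomials, which require $q$ to be large in terms of $p$.

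We follow the familiar strategy of combining a linear vanishing range in cohomology with an exponential bound for Betti numbers; see \cite{EVW,Sa} and, for M\"obius and character sums over Hurwitz spaces, \cite{ES,Ma}. The vanishing theorem that we need is Theorem \ref{vanishing}. It concerns sheaves on a space of polynomial vectors $x(t)$ whose stalks are tensor products over the zeros of $F(x(t))$. By the Lefschetz theorem for perverse sheaves, their cohomology in the top degrees comes from the vectors
$$x=(t-z_1)\cdots(t-z_m)\,y,$$
even when $m$ is proportional to the degree. We fix $y$, distribute the zeros of $F(y)$ among the $z_l$, and let each $z_l$ move and collide with the zeros assigned to it. The resulting monodromy kills the top cohomology in many of the $m$ variables, and the K\"unneth formula adds up the gains. The local models that we use are of the kind introduced by Drinfeld \cite{Dr}, and their factorization is modelled on that of zastava spaces \cite{FM}.

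\subsection{Some notation} We write $C=\PP^1$ for the curve with function field $K$, and $k$ for an algebraic closure of $\Fq$. A place $v$ has ring of integers $\cO_v$, uniformizer $\varpi_v$ and residue field $\mathbb F_v$, of order $q_v$. A point with coprime polynomial coordinates of maximal degree $d$ has height $q^d$. We put $h=\deg F$.

Sheaves are constructible $\Ql$-sheaves, $\ell\ne p$. Cohomology is taken over $k$, and Tate twists are omitted. A complex $\cK$ lies in $\pD^{\le e}$ if $\dim\operatorname{supp}\cH^b\cK\le e-b$ for all $b$. For such a complex on a variety $Z$ we have $H^b_c(Z,\cK)=0$ for $b>e+\dim Z$. By Artin's theorem, direct images under affine morphisms preserve $\pD^{\le e}$ \cite[4.1.1]{BBD}. For sheaves on algebraic stacks we refer to \cite{LO}.

Implied constants, and the meaning of ``$d$ is large'', may depend on all the fixed objects. Only the lower bound for $q$ must depend on $c$ alone.

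\section{Lattices of polynomial vectors}

\subsection{Basic notions} \label{ssbasic}
Fix a tame datum of complexity at most $c$ satisfying \eqref{C}, with the $F_i$ and $\Theta$ primitive in $\Fq[t][x]$. Fix a vector $x_0$ with coprime polynomial coordinates, of maximal degree $d_0$, such that $F(x_0)\ne0$.

Let $S$ be a finite set of places containing $\infty$ and the primes dividing $F(x_0)$. We take $S$ so large that $F$ and $\Theta$ remain coprime at every point of $C\smallsetminus S$, that $\{F=0,\ \Theta\ne0\}$ is smooth over $C\smallsetminus S$, and that the covers $Y_i$ extend over $C\smallsetminus S$ with the same equations and groups. From now on $D_i^\circ$ and $Y_i$ denote these models. A point of $D_i^\circ(\mathbb F_v)$ above $v\notin S$ then has a Frobenius class in $\Gamma_i$.

Over $k$ we write $F=\prod_\alpha F_\alpha$ with $F_\alpha$ irreducible in $k[t][x]$. There are at most $h$ indices $\alpha$. If $F_\alpha$ divides $F_i$, we choose a connected component $Y_\alpha$ of the cover above the corresponding component $D_\alpha^\circ$. It is Galois with group $\Gamma_\alpha=\Gamma_i^0$.

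Both lower bounds of the introduction will be deduced from the following statement, whose proof ends in \S\ref{sssmall}.

\begin{theorem}\label{mainthm}
Suppose that $q\ge q_0(c)$ and that $S$ is sufficiently large. Let $\Omega_i\subset\Gamma_i$ be subsets which are stable under conjugation and contain $1$, and put $\delta_i=|\Omega_i|/|\Gamma_i|$ and $\Delta=\sum(1-\delta_i)$. Fix a neighbourhood of $x_0$ in $\prod_{v\in S}\PP^n(K_v)$. Then, for large $d$, there are
$$\gg q^{(n+1)d}\,d^{-\Delta}$$
points $x\in\PP^n(K)$ of height at most $q^d$ in this neighbourhood with the following property. For every $v\notin S$, either $v(F(x))=0$, or $v(F(x))=1$ and $x$ reduces to a point of some $D_i^\circ$ with Frobenius in $\Omega_i$.
\end{theorem}

Here $x$ is represented by a vector which is primitive at $v$.

\subsection{Markings} \label{sslattices}
A \emph{marking} $\mm$ is a finite set of places $v\notin S$, together with points $\xi_v\in\PP^n(\cO_v/\varpi_v^2)$ such that $v(F(\xi_v))=1$ and $\Theta(\xi_v)$ is a unit. Its degree is the sum of the degrees of its places. We write $\Sigma$ for the union of $S$ and these places.

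Fix a large integer $e_0$. Let $\cE=\cE(d,\mm)\subset\cO_C(d\infty)^{n+1}$ be the sheaf of vectors which are proportional to $x_0$ modulo $\varpi_v^{e_0}$ for $v\in S$, and proportional to $\xi_v$ modulo $\varpi_v^2$ at the marked places. (At infinity, $x_0$ stands for the primitive vector $t^{d-d_0}x_0$.) \emph{We always assume that $d$ is large and that $\deg\mm\le d/16$; all estimates will be uniform in $\mm$.} Then $\cE$ contains $\cO_C(d\infty-W)^{n+1}$ for an effective divisor $W\ge\Sigma$ of degree at most $d/4$. Hence, for every effective divisor $w$,
\begin{equation}\label{surj}
H^0(\cE(-r\infty))\to H^0(\cE(-r\infty)|_w)\ \text{ is onto if }\ 0\le r\le d/4,\ \deg w\le d/2.
\end{equation}
We regard these spaces of sections as affine spaces.

The values of $F_\alpha$ on $\cE$ generate a line bundle, of degree at least $3d/4$, and $F_\alpha$ is a non-zero polynomial map to it on every fibre. We consider $F_\alpha(x)$ as a section of this bundle, and likewise $F_i(x)$ and $F(x)$. The words ``zero'' and ``divisor'' refer to these sections. The divisor of $F(x)$ has degree at most $hd$.

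For $a\in\Sigma(k)$, let $\ell_a(x)$ be the value at $a$ of the factor of proportionality in the definition of $\cE$. The linear forms $\ell_a$ are independent by \eqref{surj}. Since $e_0$ is large, $F_\alpha$ is a non-zero multiple of $\ell_a^{\deg F_\alpha}$ on the fibre at $a$. Thus
$$\cA=\{x\in H^0(\cE):\ \ell_a(x)\ne0\text{ for all }a\in\Sigma(k)\}$$
is the set where $F(x)$ has no zero in $\Sigma$. For large $e_0$ the points of $\cA(\Fq)$ lie in the given neighbourhood of $x_0$.

A zero $a$ of $F(x)$ is \emph{good} if it is simple, $a\notin\Sigma$ and $\Theta(x)(a)\ne0$. Let $\cU\subset\cA$ be the open set where all zeros are good.

\subsection{A codimension estimate} Fix $0\le r\le d/4$, and let $J$ be the variety of pairs formed by a point $a\in C$ and a section of $\cE(-r\infty)$ on the divisor $(h+1)a$. The pairs for which $F$ vanishes at $a$ form a divisor in $J$. Those for which $a$ is moreover not a good zero form a closed subset of codimension at least two.

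\begin{lemma}\label{codim}
Let $\Xi\subset J$ be closed of codimension at least two, and let $(h+1)m\le d/2$. Consider the $y\in H^0(\cE(-r\infty))$ such that either $F(y)=0$, or the zeros $a$ of $F(y)$ with $(a,y)\in\Xi$ have total multiplicity at least $m$. They form a set of codimension at least $m/2h$.
\end{lemma}

\begin{proof}
At a fixed point $a$, the condition $\operatorname{ord}_aF(y)\ge\mu$ has codimension at least $\mu/h$ among jets. Indeed, in suitable local coordinates $F$ is a unit times a monic polynomial of degree $h$ in the first coordinate. Once the other coordinates are given, the first $\lceil\mu/h\rceil$ coefficients of the first one can take only finitely many values. This also settles the case $F(y)=0$.

In the other case there are distinct points $a_\nu$ and integers $\mu_\nu\ge1$ with sum $m$ such that $(a_\nu,y)\in\Xi$ and $\operatorname{ord}_{a_\nu}F(y)\ge\mu_\nu$. These conditions concern a divisor of degree at most $(h+1)m$, so they are independent by \eqref{surj}. Letting the points move, we find a codimension at least $\sum_\nu(\max(2,\mu_\nu/h)-1)\ge m/2h$.
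\end{proof}

\section{Factorization and monodromy}

In this section we define the sheaves, and we compute the monodromy produced by a common zero of the coordinates of $x$ as it moves along $C$.

\subsection{Local models} Let $\cB$ be the algebraic stack of triples $(w,M,\bar x)$, where $w$ is an effective divisor on $C$, $M$ is a line bundle on $w$, and $\bar x$ is a section of $\cE|_w\otimes M$ with $F(\bar x)=0$. It is the quotient of the scheme of pairs $(w,\bar x)$, with $M$ trivial, by the smooth group scheme of units on $w$. Multiplying $\bar x$ by a unit does not change the point of $\cB$, and twisting $\cE$ by a line bundle does not change $\cB$. We omit $M$ from the notation. The \emph{good locus} of $\cB$ is the open set where $w$ is reduced and disjoint from $\Sigma$, and $\Theta(\bar x)$ is invertible.

Let $Z_i$ be the set of points of $w$ at which $F_i(\bar x)$ vanishes. These sets are the fibres of a finite morphism to $\cB$. Taking the direct image of the constant sheaf, and then exterior powers, we get a sheaf with stalks
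$$\textstyle\bigotimes_{i=1}^s\bigwedge^{\bullet}\bigl(\Ql^{\,Z_i}\bigr).$$
We restrict it to the open set where $w$ is disjoint from $\Sigma$, extend it by zero, and call the result $\cM$. It is graded by the exterior degrees $j=(j_1,\dots,j_s)$, and we put $|j|=\sum j_i$.

Let $\rho=(\rho_i)$ be a tuple of irreducible representations of the $\Gamma_i$, regarded as a lisse sheaf on $\bigsqcup D_i^\circ$. On the good locus there is a lisse sheaf $\cR_\rho$ with stalks $\bigotimes_{a\in w}\rho_{(a,\bar x(a))}$. Let $\cM_\rho$ be the extension by zero of $\cM\otimes\cR_\rho$ from the good locus.

The letter $\cF$ will denote either $\cM$ or $\cM_\rho$, and $\cF_j$ its graded pieces. These sheaves \emph{factorize}: disjoint union is an \'etale map from an open part of $\cB\times\cB$ to $\cB$, and it pulls $\cF$ back to $\cF\boxtimes\cF$, compatibly with the gradings. We pull $\cF$ back by $x\mapsto(\dv F(x),x)$ and extend it by zero where $F(x)=0$. This gives sheaves, still called $\cF$, on the spaces $H^0(\cE(-r\infty))$ and on their projectivizations.

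\begin{lemma}\label{smooth}
Let $0\le r\le d/4$. Let $Q$ be the scheme of $x\in H^0(\cE(-r\infty))$ with $F(x)\ne0$, together with a decomposition $\dv F(x)=w_0+\dots+w_u$ into disjoint divisors. Then $Q$ is \'etale over $H^0(\cE(-r\infty))$. Where $\deg(w_1+\dots+w_u)\le d/2$, the map $Q\to\cB^u$ given by $w_1,\dots,w_u$ is smooth.
\end{lemma}

\begin{proof}
Addition of disjoint divisors is \'etale, which gives the first claim. Consider the scheme of $x$ and disjoint divisors $w_1,\dots,w_u$ on which $F(x)$ vanishes. By \eqref{surj} it is an affine space bundle over the scheme of tuples $(w_\nu,x|_{w_\nu})$, which is smooth over $\cB^u$. It contains $Q$ as an open subset.
\end{proof}

\subsection{Moving a common zero} \label{ssmonodromy}
We work over $k$. Let $1\le r\le d/4$ and $y\in H^0(\cE(-r\infty))$ with $F(y)\ne0$. Let $A$ be a set of good zeros of $F(y)$ which contains a zero of every $F_\alpha(y)$, with $h+|A|\le d/2$. Let $T\subset C\smallsetminus\Sigma$ be an open set whose intersection with $\dv F(y)$ is $A$.

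Consider the scheme of Lemma \ref{smooth} formed by the $x\in H^0(\cE((1-r)\infty))$ with one distinguished part $w$ of $\dv F(x)$. The curve $T$ is embedded in it by
\begin{equation}\label{curve}
z\longmapsto x=(t-z)y,\qquad w=hz+\textstyle\sum_{a\in A}a.
\end{equation}
Let $Q$ be the connected component containing $T$. Over the geometric generic point of $Q$, the divisor $w$ is a set $R=\bigsqcup R_\alpha$ of good zeros, which we call \emph{roots}. Let $\tilde R$ be the set of their lifts to the covers $Y_\alpha$. The Galois group of $k(Q)$ acts on $\tilde R$ through a subgroup of $\prod_\alpha\Gamma_\alpha\wr\mathfrak S(R_\alpha)$. Let $\tilde Q$ be the normalization of $Q$ in the corresponding extension, and fix an irreducible curve $\tilde T\subset\tilde Q$ above $T$.

Let $\Pi$ be the decomposition group of $\tilde T$. For $a\in A$, let $I_a$ be the inertia group of a point of $\tilde T$ above $a$. Along $\tilde T$, exactly $h$ roots specialize to $z$; we call them \emph{moving}. The other roots, which we call \emph{fixed}, specialize bijectively to the points of $A$.

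By a \emph{transposition} we mean an element of order two of the wreath product which interchanges the lifts of two roots in the same $R_\alpha$ and fixes all other lifts.

\begin{proposition}\label{monodromy}
The group $G$ generated by $\Pi$ and the $I_a$ contains all transpositions.
\end{proposition}

\begin{proof}
Let $\hat D_\alpha\subset(C\smallsetminus\Sigma)\times\Aff^{n+1}$ be the cone $F_\alpha=0$. Let $Q_\alpha$ be the scheme of pairs $(x,a)$, where $x\in Q$ and $a\in w$ is a zero of $F_\alpha(x)$. It is finite over $Q$, with generic fibre $R_\alpha$. The evaluation map $Q_\alpha\to\hat D_\alpha$ is smooth, so normalization commutes with pull-back along it.

\emph{The group $\Pi$ fixes the lifts of the fixed roots, and it is transitive on the lifts of the moving roots in $R_\alpha$.} The first claim holds because, on $T\smallsetminus A$, a fixed root is a good zero at which the projective point $x(a)$ is constant. For the second, let $\hat Y_\alpha$ be the normalization of $\hat D_\alpha$ in the pull-back of $Y_\alpha$. The orbits of $\Pi$ on the lifts of $R_\alpha$ correspond to the points of $Q_\alpha\times_{\hat D_\alpha}\hat Y_\alpha$ above the generic point of $T$. Those coming from moving roots are therefore in bijection with the points of $\hat Y_\alpha$ above the generic point of the zero section of $\hat D_\alpha$. Now $\hat Y_\alpha$ is the spectrum of a non-negatively graded domain. The preimage of the zero section is, as a set, the spectrum of its part of degree zero, and is irreducible. So there is only one such point.

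\emph{If $a\in A$ is a zero of $F_\alpha(y)$, then $I_a$ contains a transposition of the fixed root $a$ with a moving root.} The orbits of $I_a$ on the roots in $R_\alpha$ which specialize to $a$ correspond to the points of the normalization of $\hat D_\alpha$ above $(a,0)$. The punctured line $\{(a,\lambda y(a)):\lambda\ne0\}$ lies in the smooth locus of $\hat D_\alpha$, and its closure picks out one such point $\beta$. Along $T$ the fixed root $a$ evaluates to $(a,(a-z)y(a))$. It therefore belongs to the orbit $\beta$.

Choose a section $x_1$ with $x_1(a)=y(a)$ and $\operatorname{ord}_aF(x_1)\ge2$. This is possible because $\hat D_\alpha$ is smooth over $C$ at $(a,y(a))$. By Euler's identity, for $x=(t-a)y+\lambda x_1$ the section $F(x)$ has a multiple zero at $a$. Lift this line to a curve in $Q$ through the point $a\in T$. At its generic point, the multiple zero evaluates to the smooth point $(a,\lambda y(a))$, above which the cover is \'etale. By Lemma \ref{smooth}, the corresponding part of $w$ can be deformed arbitrarily, and independently of the rest of $w$. Hence this generic point lies on a divisor of $Q$ along which two roots of that part coincide, and whose inertia is generated by a transposition. By going down in $\tilde Q$, we find such a transposition in $I_a$. Its two roots specialize first to $(a,\lambda y(a))$ and then to $\beta$. After conjugating in $I_a$, we may assume that one of them is the fixed root $a$. The other one also specializes to $a$, so it is moving.

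Conjugating by $\Pi$, we obtain every transposition of a fixed root with a moving root in the same $R_\alpha$. Each $R_\alpha$ contains roots of both kinds, so these generate all the others.
\end{proof}

\subsection{Exceptional characters} Let $\chi=(\chi_i)$ be a tuple of characters of the $\Gamma_i$. The sheaf $\cR_\chi$ has rank one and finite order prime to $p$. Its trace at a point $x\in\cU(\Fq)$ is the product of the values of $\chi$ on the Frobenius classes at the places dividing $F(x)$ outside $\Sigma$. This product may be forced to be trivial by a reciprocity law.

\begin{definition}
A tuple $\chi$ of characters is \emph{exceptional} if there is an $M\ge1$ such that, for the empty marking and all large $d\equiv d_0\pmod M$, the trace of $\cR_\chi$ is $1$ at every point of $\cU(\Fq)$. All other tuples $\rho$ of irreducible representations are \emph{non-exceptional}.
\end{definition}

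The exceptional tuples form a finite group.

\begin{lemma}\label{reciprocity}
If $\Pi$ acts trivially on the generic stalk of $\cR_\chi$, for some choice of the objects in \S\ref{ssmonodromy}, then $\chi$ is exceptional.
\end{lemma}

\begin{proof}
Away from $\Sigma$ the stack $\cB$ does not depend on $\mm$ or on $d$. We now take the empty marking and any large $d$. Let $J_0\subset J$ be the open set of jets $(z,y)$ with $z\notin S$ and $F(y)(z)\ne0$. It maps to the smooth locus of $\cB$ by $(z,y)\mapsto(hz,(t-z)y)$. The hypothesis says that $\cR_\chi$ extends to a lisse sheaf near the image of the generic point of a certain curve $z\mapsto(z,y)$, and that it is geometrically trivial along that curve. Since $J_0$ is irreducible, $\cR_\chi$ extends near the image of the generic point of $J_0$.

We claim that $\cR_\chi$ extends from $\cU$ to a lisse sheaf on $\cA$. Where $\Theta(x)$ vanishes at no zero of $F(x)$, it extends as the norm of $\chi$ along the finite flat scheme $\dv F(x)$. The rest of $\cA$ is the union of the irreducible closed sets
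$$\cA_Z=\{x:\ (z,x(z))\in Z\text{ for some }z\},$$
where $Z$ runs over the components of $\{F=\Theta=0\}\subset(C\smallsetminus S)\times\Aff^{n+1}$. Each $Z$ is a cone which dominates $C$, so it contains the zero section. Hence $\cA_Z$ contains $(t-z)y$ for generic $(z,y)$. At that point all the zeros other than $z$ are good, and $\cR_\chi$ extends near it by factorization. Thus $\cR_\chi$ extends at the generic point of each $\cA_Z$, and the claim follows from the purity of the branch locus.

Over $k$ we therefore have $\cR_\chi\simeq\bigotimes_{a\in S(k)}\cL_{\psi_a}(\ell_a)$ for certain Kummer sheaves $\cL_{\psi_a}$. Every point of $J_0$ is the jet of some $y$ with only good zeros. By Lemma \ref{smooth}, it follows that $\cR_\chi$ extends near the whole image of $J_0$. As $J_0$ is open in an affine space, the pull-back of this extension has the form
$$\bigotimes_{a\in S(k),\,a\ne\infty}\cL_{\psi'_a}(a-z)\ \otimes\ \bigotimes_\alpha\cL_{\psi'_\alpha}\bigl(F_\alpha(y)(z)\bigr).$$
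Restrict it to the curve given by a $y$ with only good zeros. There it is geometrically isomorphic to the pull-back of $\cR_\chi$ by $z\mapsto(t-z)y$, which is $\bigotimes_{a\ne\infty}\cL_{\psi_a}(a-z)$. Comparing ramification, first at the zeros of the $F_\alpha(y)$ and then at $S$, gives $\psi'_\alpha=1$ and $\psi'_a=\psi_a$. The hypothesis now shows that $\psi_a=1$ for $a\ne\infty$. Since $\cR_\chi$ is invariant under scalars, also $\psi_\infty=1$. Thus $\cR_\chi$ is geometrically constant on $\cA$, and it has the same trace at all points of $\cA(\Fq)$.

To compute this trace, let $M$ be the exponent of $\prod\Gamma_i$, and let $d=d_0+M\nu$ with $\nu$ large. For a monic prime $P$ of degree $\nu$, the extended sheaf has a trace $\theta(P)$ at the point $(h\dv P,Px_0)$ of $\cB$, and $\theta(P)^M=1$. Choose distinct primes $P_1,\dots,P_M$ of degree $\nu$ with the same value of $\theta$. The vector $P_1\cdots P_Mx_0$ lies in $\cA(\Fq)$. By factorization the trace there is $\prod\theta(P_l)=1$.
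\end{proof}

\section{The vanishing theorem}

\subsection{Statement} In this section we work over $k$. Put
$$m=\Bigl\lfloor\frac d{16h}\Bigr\rfloor,\qquad \kappa=\frac d{640h^2}.$$

\begin{theorem}\label{vanishing}
Suppose that either
\begin{enumerate}
\item[(a)] $\cF=\cM$ and $|j|\ge d/4$, or
\item[(b)] $\cF=\cM_\rho$ with $\rho$ non-exceptional, and $j$ is arbitrary.
\end{enumerate}
Then $H_c^b(\cA,\cF_j)=0$ for $b>2\dim\cA-\kappa$.
\end{theorem}

Let $P_r$ be the projectivization of $H^0(\cE((r-m)\infty))$, for $0\le r\le m$, and let $N_r=N_0+(n+1)r$ be its dimension. The sheaf $\cF$ on $H^0(\cE)$ vanishes outside $\cA$ and comes from $P_m$. It is therefore enough to prove that $H^{2N_m-i}(P_m,\cF_j)=0$ for $i<\kappa$.

\subsection{Imposing common zeros} Let $\Conf_r$ be the affine variety of $r$-tuples of distinct points of $C\smallsetminus\Sigma$. Consider the closed immersion
$$\iota_r:\Conf_r\times P_0\to\Conf_r\times P_r,\qquad(z,y)\mapsto\bigl(z,(t-z_1)\cdots(t-z_r)y\bigr),$$
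and put $\cK_r=\iota_r^!\cF[2(n+1)r]$. Like $\cF$, it is graded.

\begin{lemma}\label{Lefschetz}
We have $\cK_r\in\pD^{\le N_0+r}$. If $i\le N_0$ and
\begin{equation}\label{goal}
H_c^{2(N_0+m)-i}(\Conf_m\times P_0,\cK_{m,j})=0,
\end{equation}
then $H^{2N_m-i}(P_m,\cF_j)=0$.
\end{lemma}

\begin{proof}
The case $r=0$ of the first claim is clear. For $r>0$, let $f$ be the inclusion of the complement of the image of $\iota_r$. This complement is the union of $(n+1)r$ affine open sets, each defined by the non-vanishing of one coordinate of one $x(z_l)$. By Artin's theorem and the \v Cech spectral sequence, both $Rf_*f^*\cF$ and its direct image on $\Conf_r$ lie in $\pD^{\le N_r+r+(n+1)r-1}$. The triangle
$$\iota_{r*}\iota_r^!\cF\to\cF\to Rf_*f^*\cF$$
gives the first claim.

Now take $r=m$. Since $P_m$ is proper, the last term of the triangle has no compactly supported cohomology in degrees $\ge N_m+2m+(n+1)m$. For $i\le N_0$, the group in \eqref{goal} therefore maps onto $H_c^{2N_m+2m-i}(\Conf_m\times P_m,\cF_j)$. The latter contains $H_c^{2m}(\Conf_m)\otimes H^{2N_m-i}(P_m,\cF_j)$.
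\end{proof}

\subsection{A product formula} Let $\cB^{(r)}\subset\Conf_r\times\cB$ be the reduced closed substack where all $z_l$ belong to $w$ and $\bar x(z_l)=0$. Let $\cN$ be the $!$-restriction of $\cF$ to it, shifted by $[2(n+1)r]$. For $r=0$ this is $\cF$ itself.

\begin{lemma}\label{product}
Let $y\in P_0(k)$ with $F(y)\ne0$, and suppose that the zeros of $F(y)$ which are not good have total multiplicity at most $m$. Let $r\le m$, and let $Z\subset\Conf_r$ be a connected subvariety, over which we are given a decomposition
$$h(z_1+\dots+z_r)+\dv F(y)=\textstyle\sum_\nu w_\nu$$
into disjoint families of divisors. Let $\varphi_\nu:Z\to\cB^{(r_\nu)}$ be given by the $r_\nu$ points $z_l$ which belong to $w_\nu$, the divisor $w_\nu$, and the vector $y\prod_{z_l\in w_\nu}(t-z_l)$. Then there is a graded isomorphism
$$\cK_r|_{Z\times\{y\}}\simeq\textstyle\bigotimes_\nu\varphi_\nu^*\cN.$$
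\end{lemma}

\begin{proof}
The decomposition lifts $\iota_r(Z\times\{y\})$ to the \'etale scheme over $\Conf_r\times P_r$ which parametrizes decompositions of $\dv F(x)$. A neighbourhood of this lift maps to $\prod_\nu(\Conf_{r_\nu}\times\cB)$. On it, $\cF$ is the pull-back of $\boxtimes_\nu\cF$, and the image of $\iota_r$ is, as a set, the preimage of $\prod_\nu\cB^{(r_\nu)}$. The K\"unneth formula and the base change map give a morphism from the pull-back of $\boxtimes_\nu\cN$ to $\cK_r$.

We check \'etale locally that it is an isomorphism. Near a point of the lift we can split off the good zeros of $F(x)$, which contribute a lisse tensor factor to both sides. The remaining zeros have total multiplicity at most $m+(h+1)m\le d/2$. By Lemma \ref{smooth} they define a smooth map to the product of the models, and smooth base change applies.

Finally, $t-z_l$ is a unit on $w_\nu$ if $z_l\notin w_\nu$. So the $\nu$-th component of our map restricts to $\varphi_\nu$.
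\end{proof}

\subsection{A single common zero} Let $z\in C\smallsetminus\Sigma$ and $y\in H^0(\cE(-m\infty))$. We say that $z$ is \emph{generic} for $y$ in either of the following cases:
\begin{enumerate}
\item[(G0)] $F(y)(z)\ne0$, and the cohomology sheaves of $\cN$ are lisse near the point $(z,hz,(t-z)y)$ of $\cB^{(1)}$;
\item[(G1)] $z$ is a good zero of $F(y)$ and, near the point $(z,(h+1)z,(t-z)y)$, the cohomology sheaves of $\cN$ are lisse on the locus $w=(h+1)z$ and on its complement.
\end{enumerate}
These conditions depend only on the image of $(z,y)$ in $J$. By Lemma \ref{smooth}, the space of pairs $(z,y)$ is \'etale locally smooth over $\cB^{(1)}$. In the second case the locus $w=(h+1)z$ pulls back to the smooth divisor $F(y)(z)=0$. Hence (G0) defines a dense open subset of $J$, and (G1) defines a dense open subset of the divisor $F(y)(z)=0$ in $J$.

\begin{proposition}\label{oneblock}
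Let $A$ and $T$ be as in \S\ref{ssmonodromy}, with $r=m$, except that for the moment $A$ need not contain a zero of every $F_\alpha(y)$. Suppose that all points of $T$ are generic for $y$. Let $\cN_A$ be the pull-back of $\cN$ to $T$ by \eqref{curve}.
\begin{enumerate}
\item The complex $\cN_A$ lies in degrees $\le1$, and in degrees $\le0$ outside $A$. In particular $H_c^b(T,\cN_A)=0$ for $b>2$.
\item Suppose that $A$ contains a zero of every $F_\alpha(y)$. Then $H_c^2(T,\cN_{A,j})=0$ if $\cF=\cM$ and $|j|>h$, and also for all $j$ if $\cF=\cM_\rho$ with $\rho$ non-exceptional.
\end{enumerate}
\end{proposition}

\begin{proof}
On the scheme $Q$ of \S\ref{ssmonodromy}, let $\cF_w$ be the pull-back of $\cF$ by the distinguished part $w$. Let $Q'\subset(C\smallsetminus\Sigma)\times Q$ be the smooth subscheme where $z\in w$ and $x(z)=0$. We denote the pull-back of $\cN$ to $Q'$ by the same letter. As in Lemma \ref{Lefschetz}, it lies in $\pD^{\le\dim Q'}$. By factorization and genericity, its cohomology sheaves near $T$ are lisse on the smooth divisor $F(y)(z)=0$ and on its complement. The curve $T$ meets this divisor transversally, in $A$. This proves (1).

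Write $(-)^\vee=R\sHom(-,\Ql)$. By duality on the smooth schemes involved, $\cN^\vee$ is the pull-back of $\cF_w^\vee$ to $Q'$, and $H_c^2(T,\cN_A)$ is dual to $H^0(T,\cH^0(\cN_A^\vee))$. We claim that
\begin{equation}\label{dual}
\cH^0(\cN_A^\vee)=\cH^0(\cN^\vee)|_T=\sHom(\cF_w,\Ql)|_T.
\end{equation}
The first equality is clear outside $A$. Near $a\in A$, let $f$ be the inclusion of the complement of the divisor. Replacing $\cN$ by the cone of $f_!\tau_{\le-1}f^*\cN\to\cN$ changes neither side, because the dual of the first term lies in degrees $\ge1$, on $Q'$ as well as on $T$. This cone is built from lisse sheaves on the divisor and from $f_!\cH^0(f^*\cN)$. The inertia along the divisor acts on the last sheaf through a subquotient of $I_a$. That group moves the lifts of at most $h+1$ roots, so its order is prime to $p$ by tameness of the datum. By Abhyankar's lemma, duality for a tamely ramified sheaf commutes with restriction to a transversal curve. The same is true of the lisse sheaves on the divisor, and \eqref{dual} follows.

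A homomorphism from $\cF_w$ to the constant sheaf, on a strict localization of $Q$, is determined by its effect on the generic stalk $V$. Hence a section of \eqref{dual} is determined by a linear form on $V$. This form is invariant under $\Pi$ and under every $I_a$, and thus under the group $G$ of Proposition \ref{monodromy}. It remains to see that the relevant part of $V$ has no $G$-invariants.

For $\cF=\cM$ we have $V=\bigwedge^\bullet(\Ql^{\,R})$, and $G$ maps onto $\prod_\alpha\mathfrak S(R_\alpha)$. The invariants have degree at most one for each $\alpha$, hence total degree at most $h$.

For $\cF=\cM_\rho$ we have $V=\bigwedge^\bullet(\Ql^{\,R})\otimes\bigotimes_R\rho$. Products of two transpositions of the same two roots give all the elements $(\gamma,\gamma^{-1})\in\Gamma_\alpha^2$, and the group that these generate contains $[\Gamma_\alpha,\Gamma_\alpha]\times1$. If some $\rho_i$ has dimension greater than one, it has no invariants under $[\Gamma_i,\Gamma_i]$, and we conclude by \eqref{C}. Otherwise $\rho$ is a non-exceptional tuple of characters. By Lemma \ref{reciprocity}, some $g\in\Pi$ acts non-trivially on the line $\bigotimes_R\rho$. Transpositions act trivially on this line. Multiplying $g$ by transpositions, we get an element of $G$ which fixes every root and acts on $V$ by a scalar different from $1$.
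\end{proof}

\subsection{End of the proof} We have to prove \eqref{goal} for $i<\kappa$. There is an open set $P_0^\circ\subset P_0$, with complement of codimension at least $\kappa$, whose points $y$ have the following properties:
\begin{enumerate}
\item[(P1)] $F(y)\ne0$, and its non-generic zeros have total multiplicity less than $m$;
\item[(P2)] all but finitely many points of $C$ are generic for $y$;
\item[(P3)] for every $r\le m$, the restriction of $\cK_r$ to $\Conf_r\times\{y\}$ lies in degrees $\le r+\kappa$.
\end{enumerate}
For (P1) this is Lemma \ref{codim}. If (P2) fails then (G0) fails at every point, and its failure at $m$ general points already has codimension at least $m$ by \eqref{surj}. For (P3), the support of $\cH^b\cK_r$ has dimension less than $N_0-\kappa$ when $b>r+\kappa$.

Since $\cK_m\in\pD^{\le N_0+m}$, the part of $\Conf_m\times P_0$ outside $P_0^\circ$ has no compactly supported cohomology above degree $2(N_0+m)-\kappa$. By the Leray spectral sequence over $P_0^\circ$, it suffices to show that for every $y\in P_0^\circ(k)$,
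\begin{equation}\label{slice}
H_c^b(\Conf_m\times\{y\},\cK_{m,j})=0\quad\text{for }b>2m-\kappa.
\end{equation}

\subsubsection{The strata.} Let $E\supset\Sigma$ be the finite set of points which are not generic for $y$. Each $F_\alpha(y)$ has at least $d/2$ zeros, counted with multiplicity, and hence at least $m$ generic ones. For each $\alpha$, distribute the generic zeros of $F_\alpha(y)$ as evenly as possible among $m$ sets $A_1,\dots,A_m$. Then every $A_l$ contains a zero of every $F_\alpha(y)$, and
$$|A_l|\le hd/m+h\le18h^2.$$
Put $T_l=C\smallsetminus(E\cup\bigcup_{l'\ne l}A_{l'})$.

We partition $\Conf_m$ into finitely many locally closed strata by fixing the set $I=\{l:z_l\in T_l\}$ and the values of the $z_l$ with $l\notin I$. We call the latter points \emph{frozen}. Fix a stratum $Z$ and put $u=m-|I|$. For $l\in I$, remove the frozen points from $T_l$ and $A_l$, and call the results $T'_l$ and $A'_l$. Then $Z$ is the complement of the diagonals in $\prod_{l\in I}T'_l$, and $A'_l=A_l$ for all but at most $u$ indices $l\in I$.

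Apply Lemma \ref{product} to the divisors $w_l=hz_l+\sum_{a\in A'_l}a$, for $l\in I$, and the remaining divisor $w_0$, which is constant on $Z$. We get
$$\cK_m|_{Z\times\{y\}}\simeq V\otimes\bigl(\boxtimes_{l\in I}\,\cN_{A'_l}\bigr)\big|_Z,$$
where $V$ is now a graded complex of vector spaces. Apply the same lemma to the point of $\Conf_u$ formed by the frozen points. It shows that a stalk of $\cK_u$ is the tensor product of $V$ with a non-zero vector space. By (P3), $V$ lies in degrees $\le u+\kappa$.

The part of degree $j$ is a direct sum of complexes $V_{j^{(0)}}\otimes\boxtimes_l\,\cN_{A'_l,j^{(l)}}$, with $j^{(0)}+\sum_lj^{(l)}=j$. Fix a non-zero summand; then $|j^{(l)}|\le\deg w_l$ for each $l$, including $l=0$. Call $l\in I$ \emph{active} if $H_c^2(T'_l,\cN_{A'_l,j^{(l)}})=0$, and let $e$ be the number of active indices.

\subsubsection{Removing the diagonals.} The extension by zero of the constant sheaf on $Z$ has the usual resolution attached to the arrangement of diagonals. Its terms are sums of constant sheaves on partial diagonals, each placed in the degree equal to its codimension. A partial diagonal corresponds to a partition of $I$, and its contribution is a tensor product over the parts.

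By Proposition \ref{oneblock}(1), a part with one element contributes in degrees $\le2$, and in degrees $\le1$ if it is active. A part with $\sigma\ge2$ elements gives a curve which meets none of the $A_l$, carrying a complex in degrees $\le0$. Including the shift, it contributes in degrees
$$\le2+(\sigma-1)\le2\sigma-\sigma/2.$$
So our summand has no compactly supported cohomology on $Z$ above degree
\begin{equation}\label{bound}
(u+\kappa)+2|I|-\frac e2=2m+\kappa-\frac{2u+e}2.
\end{equation}

\subsubsection{Counting the active indices.} In case (b), every $l\in I$ with $A'_l=A_l$ is active by Proposition \ref{oneblock}(2). Hence $2u+e\ge m$.

In case (a), an inactive index with $A'_l=A_l$ has $|j^{(l)}|\le h$. There are at most $e+u$ other indices in $I$, and for them $|j^{(l)}|\le h+18h^2$. Moreover $\deg w_0\le m+u(h+1+18h^2)$. Adding up,
$$d/4\le|j|\le(h+1)m+20h^2(2u+e)\le d/8+20h^2(2u+e).$$

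In both cases $2u+e\ge d/(160h^2)=4\kappa$. Thus \eqref{bound} is at most $2m-\kappa$. This proves \eqref{slice}, and with it Theorem \ref{vanishing}. \qed

\section{Prime values}

In this section we turn the vanishing theorem into a count of primes, and then we sum over the markings. For $x\in\cA$ write $F_i(x)=W_i\,u_i(x)$, where $W_i\in\Fq[t]$ is the fixed factor supported on $\Sigma$. The polynomial $u_i=u_i(x)$ is prime to $\Sigma$, and its degree is independent of $x$ and lies between $3d/4$ and $hd$. Put $u=u_1\cdots u_s$ and $N=\dim\cA$. By \eqref{surj},
\begin{equation}\label{sizeA}
|\cA(\Fq)|=q^N\prod_{v\in\Sigma}(1-q_v^{-1})\ge2^{-d}q^N.
\end{equation}

\subsection{Betti numbers} We use Katz's bound \cite[Theorem 12]{Ka}: for a subvariety of $\Aff^a$ defined by $b$ equations of degree at most $e$, the sum of the compactly supported Betti numbers is at most $3(e+2)^{a+b}$.

\begin{lemma}\label{Betti}
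We have $\sum_b\dim H_c^b(\cA,\cF_j)\le c_1^d$, where $c_1$ depends only on $c$.
\end{lemma}

\begin{proof}
For $\cF=\cM$, let $Y'$ be the variety of $x\in\cA$ together with squarefree monic divisors $r_i$ of $u_i$ of degrees $j_i$. For $\cF=\cM_\rho$ we also require $x\in\cU$, that is, $u$ prime to $\Theta(x)\,du/dt$, and we add a root of $G_i(x,\cdot)$ modulo $u_i$ for each $i$. In both cases $Y'$ is quasi-finite over $\cA$. It carries the sign local system of the roots of the $r_i$. The direct image with compact supports of this local system contains $\cF_j$ as a direct summand, because $\rho_i$ is a summand of the regular representation.

Let $Y''\to Y'$ be obtained by adding a unit modulo each $r_i$. This is a torus over $Y'$, which becomes $\mathbb G_m^{|j|}$ when the roots are ordered. By the K\"unneth formula, the direct image with compact supports of the constant sheaf is the sum of its shifted cohomology sheaves. The lowest of these is the sign local system. It is therefore enough to bound the Betti numbers of $Y''$.

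Each condition of divisibility or invertibility defining $Y''$ can be written as a polynomial identity in $t$, with uniquely determined auxiliary polynomials of degree $O(d)$. Taking coefficients, we present $Y''$ by $O(d)$ equations of degree $O(1)$ in $O(d)$ variables. The degrees in $t$ of the fixed coefficients add only a bounded number of equations and variables, so for large $d$ these constants depend only on $c$. Katz's bound gives the result.
\end{proof}

The sheaves $\cF_j$ have weight zero. By the trace formula and Deligne's theorem \cite[3.3.1]{De}, in the two cases of Theorem \ref{vanishing} we get
\begin{equation}\label{small}
\Bigl|\sum_{x\in\cA(\Fq)}\operatorname{tr}(\operatorname{Frob}_x,\cF_j)\Bigr|\le c_1^d\,q^{N-\kappa/2}\le2^{-d}\,|\cA(\Fq)|.
\end{equation}
The last inequality holds for $q\ge q_0(c)$, by \eqref{sizeA}.

\subsection{The main term} Let $\mu$ and $\Lambda$ be the M\"obius and von Mangoldt functions of $\Fq[t]$. For $x\in\cA(\Fq)$ we have
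$$(-1)^{|j|}\operatorname{tr}(\operatorname{Frob}_x,\cM_j)=\prod_i\ \sum_{r\mid u_i,\ \deg r=j_i}\mu(r),$$
where $r$ is monic. Call this number $\mu_j(x)$. Then
\begin{equation}\label{Lambda}
\prod_i\Lambda(u_i)=(-1)^s\sum_jj_1\cdots j_s\,\mu_j(x).
\end{equation}

\begin{lemma}\label{mainterm}
There is a $\sigma>0$, independent of $d$ and $\mm$, such that
$$\sum_{x\in\cU(\Fq)}\prod_i\Lambda(u_i)\ge(\sigma+o(1))\,|\cA(\Fq)|.$$
\end{lemma}

\begin{proof}
We first sum over $\cA(\Fq)$. By \eqref{small}, the terms of \eqref{Lambda} with $|j|\ge d/4$ contribute $o(|\cA(\Fq)|)$. For $|j|<d/4$, it follows from \eqref{surj} that the average of $\mu_j$ over $\cA(\Fq)$ is exactly the coefficient of $\tau^j$ in $Z_\Sigma(\tau)=\prod_{v\notin\Sigma}Z_v(\tau)$, where
$$Z_v(\tau)=q_v^{-n-1}\sum_{x\in\mathbb F_v^{n+1}}\ \prod_{i:\,F_i(x)=0}\bigl(1-\tau_i^{\deg v}\bigr).$$

Let $K_i$ be the algebraic closure of $K$ in $K(D_i)$, and let $\nu_i(v)$ be the number of its places of relative degree one over $v$. For almost all $v$, this is the number of geometrically irreducible components of $F_i=0$ over $\mathbb F_v$. By the Lang--Weil estimate, on the polydisc $|\tau_i|\le q^{1/4s}$ we have
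$$Z_v(\tau)=1-\sum_i\nu_i(v)\,q_v^{-1}\tau_i^{\deg v}+O(q_v^{-5/4}).$$
Since $S$ is large, $|Z_v-1|\le1/2$ there for $v\notin S$. Let $\zeta_i$ be the zeta function of the curve over $\Fq$ with function field $K_i$. Then $Z_S(\tau)$ is the product of $\prod_i\zeta_i(\tau_i/q)^{-1}$ and of an Euler product which converges absolutely on the polydisc and is positive at $\mathbf 1=(1,\dots,1)$. By Weil's theorem, $\zeta_i(\tau_i/q)^{-1}$ is holomorphic for $|\tau_i|<q^{1/2}$. It has a simple zero at $1$, and it is positive just to the left of $1$. Hence
$$Z_S(\tau)=Z^*(\tau)\prod_i(1-\tau_i),\qquad\sigma:=Z^*(\mathbf 1)>0,$$
with $Z^*$ holomorphic and bounded on the polydisc.

To pass from $Z_S$ to $Z_\Sigma$ we divide by at most $d/16$ factors $Z_v$. By Cauchy's inequality the coefficients of $Z_\Sigma$ are $O(2^{d/16}q^{-|j|/4s})$. As $q>4^s$, we may complete the sum over $j$ with an error $o(1)$. The average of \eqref{Lambda} over $\cA(\Fq)$ is therefore
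$$(-1)^s\partial_1\cdots\partial_sZ_\Sigma(\mathbf 1)+o(1)=\sigma\prod_{v\in\Sigma\smallsetminus S}Z_v(\mathbf 1)^{-1}+o(1)\ge\sigma+o(1).$$

It remains to discard the $x\notin\cU$ for which all the $u_i$ are prime powers. For such an $x$, some $u_i$ has a zero which is not good, and then $u_i$ divides $(\Theta(x)\,du/dt)^2$. This divisibility defines a subvariety of $\cA$ on which no zero of $u_i$ is good. It has codimension at least $\kappa$ by Lemma \ref{codim}, and its Betti numbers are bounded as in Lemma \ref{Betti}. So it has at most $2^{-d}|\cA(\Fq)|$ rational points, each of weight at most $(hd)^s$.
\end{proof}

\subsection{Prescribing the Frobenius} For a tuple of characters $\chi$, let $\chi(\mm)$ be the product of its values on the Frobenius classes of the points of $\mm$. Call $\mm$ \emph{balanced} if $\chi(\mm)=1$ for all exceptional $\chi$. From now on $d\equiv d_0\pmod M$, where $M$ serves for all exceptional tuples.

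\begin{proposition}\label{primes}
If $\mm$ is balanced, there are $\gg d^{-s}|\cA(\Fq)|$ points $x\in\cU(\Fq)$ such that every $u_i$ is irreducible and the reduction of $x$ modulo $u_i$ has trivial Frobenius in $\Gamma_i$.
\end{proposition}

\begin{proof}
On $\cU(\Fq)$ the weight $\prod\Lambda(u_i)$ is at most $(hd)^s$, and it vanishes unless all the $u_i$ are irreducible. When they are, the trace of $\cR_\rho$ is the product of the traces of the $\rho_i$ on the Frobenius classes in question. By orthogonality, the weighted number of the points that we want, multiplied by $\prod|\Gamma_i|$, is
$$\sum_\rho\Bigl(\prod_i\dim\rho_i\Bigr)\sum_{x\in\cU(\Fq)}\operatorname{tr}(\operatorname{Frob}_x,\cR_\rho)\prod_i\Lambda(u_i).$$
By \eqref{Lambda} and \eqref{small}, the non-exceptional $\rho$ contribute $o(|\cA(\Fq)|)$.

Let $\chi$ be exceptional. A point $x\in\cU(\Fq)$ also belongs to the set $\cU$ of the empty marking, since the zeros at the marked places are good. The definition of exceptional tuples gives $\chi(\mm)\operatorname{tr}(\operatorname{Frob}_x,\cR_\chi)=1$. As $\mm$ is balanced, the trace is $1$. Thus every exceptional tuple, and in particular the trivial one, contributes the sum of Lemma \ref{mainterm}.
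\end{proof}

\subsection{The small prime factors} \label{sssmall}
We now prove Theorem \ref{mainthm}. We use the Chebotarev theorem in the following form: for every conjugacy class $\gamma\subset\Gamma_i$,
\begin{equation}\label{Cheb}
\sum_{v\notin S,\ \deg v\le y}q_v^{-n}\,\#\{\xi\in D_i^\circ(\mathbb F_v):\operatorname{Frob}_\xi=\gamma\}=\frac{|\gamma|}{|\Gamma_i|}\log y+O(1).
\end{equation}
Indeed, $D_i^\circ$ is an irreducible variety of dimension $n$ over $\Fq$. By the Lang--Weil estimate for the twists of $Y_i$, the places of degree $\nu$ contribute $a(\nu)/\nu+O(q^{-\nu/2})$, where $a$ is periodic with mean $|\gamma|/|\Gamma_i|$. Notice also that a point of $D_i^\circ(\mathbb F_v)$ has $q_v^n(1-q_v^{-1})$ lifts modulo $\varpi_v^2$ with $v(F)=1$.

Consider the markings all of whose points have Frobenius in the sets $\Omega_i$. Give each such point $\xi_v$ the weight $q_v^{-2n}(1-q_v^{-1})$, and let $g(\mm)$ be the product of the weights of the points of $\mm$. By \eqref{sizeA},
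$$|\cA(\Fq)|\asymp q^{(n+1)d}g(\mm).$$
Let $g_v=O(q_v^{-1})$ be the total weight of the allowed points at $v$. Fix a small $\theta>0$, and use only places of degree at most $\theta d$. By \eqref{Cheb} these markings have total weight
$$\prod_{\deg v\le\theta d}(1+g_v)\asymp(\theta d)^{\delta_1+\dots+\delta_s}.$$

Choose one of them at random, with probability proportional to its weight. The choices at different places are independent. The expected degree is at most $\sum g_v\deg v=O(\theta d)$, so the probability that $\deg\mm>d/16$ is $O(\theta)$. The expectation of $\chi(\mm)$ is $1$ if every $\chi_i$ is trivial on $\Omega_i$. Otherwise it tends to $0$ as $d\to\infty$, by independence and \eqref{Cheb}. Averaging over the group of exceptional tuples, we see that $\mm$ is balanced with probability at least $\prod|\Gamma_i|^{-1}+o(1)$. For small $\theta$, the balanced markings of degree at most $d/16$ therefore have total weight $\gg d^{\sum\delta_i}$.

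Apply Proposition \ref{primes} to each of them. Different markings give different vectors $x$, since $\mm$ is recovered from the prime factors of $F(x)$ outside $S$ of degree at most $d/16$. In total we obtain
$$\gg q^{(n+1)d}\,d^{\sum\delta_i-s}=q^{(n+1)d}\,d^{-\Delta}$$
vectors. Their coordinates are coprime polynomials of degree at most $d$, so at most $q-1$ of them define the same point of $\PP^n(K)$. These points have all the required properties. Since the counting function is increasing, the congruence condition on $d$ can be dropped. This completes the proof of Theorem \ref{mainthm}. \qed

\section{Brauer classes and fibrations}

\subsection{The upper bound} For completeness we include the sieve bound, following \cite{Se,LS}. It holds for every datum and every $q$.

\begin{lemma}\label{upper}
Let $\Omega_i$ and $\Delta$ be as in Theorem \ref{mainthm}. Call $v\notin S$ an \emph{obstruction} for $x$ if $v(F(x))=1$ and $x$ reduces to a point of some $D_i^\circ$ with Frobenius outside $\Omega_i$. The number of points of height at most $q^d$ without obstruction is $\ll q^{(n+1)d}d^{-\Delta}$.
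\end{lemma}

\begin{proof}
We sieve the polynomial vectors of degree at most $d$. At $v$ we exclude a set of classes modulo $\varpi_v^2$ of density $\omega_v=O(q_v^{-1})$, and $\sum_{\deg v\le y}\omega_v=\Delta\log y+O(1)$ by \eqref{Cheb}. The vectors are exactly equidistributed modulo every polynomial of degree at most $d$. Selberg's sieve therefore bounds the number of survivors by $q^{(n+1)(d+1)}/L$, where
$$L=\sum_r\ \prod_{v\mid r}\frac{\omega_v}{1-\omega_v}$$
and $r$ runs over the squarefree monic polynomials of degree at most $d/4$ prime to $S$. The argument with the expected degree in \S\ref{sssmall} gives $L\gg d^\Delta$.
\end{proof}

\subsection{Brauer classes}
\begin{proof}[Proof of Theorem \ref{Theorem1}]
The groups $\Gamma_i$ are abelian, so \eqref{C} holds, and $|\Gamma_i|=|\partial_{D_i}(\mathfrak B)|$. Take $\Omega_i=\{1\}$, and let $x_0$ be a point of the given set. For large $S$, the elements of $\mathfrak B$ extend to $\{F\ne0\}\subset(C\smallsetminus S)\times\PP^n$. Their residues along $D_i^\circ$ are exactly the characters of $\Gamma_i$.

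Let $v\notin S$ and $b\in\mathfrak B$. If $v(F(x))=0$, the image of $b(x)$ in $\Br K_v$ comes from $\Br\cO_v=0$. If $v(F(x))=1$ and $x$ reduces into $D_i^\circ$, functoriality of residues shows that the invariant of $b(x)$ at $v$ is, up to sign, the value of $\partial_{D_i}b$ on the Frobenius. A point at which $\mathfrak B$ vanishes thus has no obstruction, and Lemma \ref{upper} gives the upper bound.

For $v\in S$, the invariant of $b(x)$ is a locally constant function of $x$, so it vanishes near $x_0$. At the points provided by Theorem \ref{mainthm} all the local invariants of $b(x)$ vanish, and hence $b(x)=0$. This gives the lower bound.
\end{proof}

\subsection{Fibrations} \label{ssfibrations}
Let $\pi$ and $x_0$ be as in Theorem \ref{Theorem2}. If $E$ is a component of multiplicity one of $\pi^{-1}(D_i)$ which dominates $D_i$, let $K_E$ be the algebraic closure of $K(D_i)$ in $K(E)$. It is a separable extension, since these components are geometrically reduced.

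\begin{definition}
A datum is \emph{adapted} to $(\pi,x_0)$ if $F(x_0)\ne0$, the morphism $\pi$ is smooth over $\{F\ne0\}$, and the following holds for every $E$ as above. The field $K_E$ is the function field of an intermediate cover $Y_E$ of $Y_i\to D_i^\circ$, and some open subset of $E$, on which $\pi$ is smooth, maps onto $Y_E$ with geometrically irreducible fibres.
\end{definition}

The last condition holds over the generic point of $D_i$ as soon as $K(Y_i)$ contains the fields $K_E$. It can then be achieved by choosing $\Theta$ suitably. Thus adapted data exist whenever the divisors over which $\pi$ is not smooth are geometrically reduced.

\begin{proof}[Proof of Theorem \ref{Theorem2}]
Let $\Omega_i$ be the set of elements of $\Gamma_i$ with a fixed point in the fibre of some $Y_E$. It contains $1$, and $\delta_i=\delta_{D_i}(\pi)$. For all other divisors $\delta_D(\pi)=1$, so $\Delta=\Delta(\pi)$. For large $S$, the morphism $\pi$ has a proper model over $(C\smallsetminus S)\times\PP^n$ whose total space is smooth over $C\smallsetminus S$, and for which the conditions in the definition still hold. Its fibres over $\{F\ne0\}$ are smooth and geometrically connected.

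Let $x$ be one of the points provided by Theorem \ref{mainthm}, and let $v\notin S$. In both of the cases allowed there, the fibre over the reduction of $x$ contains a geometrically irreducible $\mathbb F_v$-variety on which $\pi$ is smooth. These varieties belong to finitely many families. Since $S$ is large, they have $\mathbb F_v$-points by the Lang--Weil estimate, and Hensel's lemma gives a $K_v$-point above $x$. For $v\in S$, the implicit function theorem shows that all fibres near $x_0$ have $K_v$-points. This proves the lower bound.

For the upper bound we may shrink the $D_i^\circ$ and enlarge $S$, so that every component of $\pi^{-1}(D_i^\circ)$ dominates $D_i^\circ$. Suppose that $v(F(x))=1$, that $x$ reduces into $D_i^\circ$, and that the fibre over $x$ has a $K_v$-point. This point extends to an $\cO_v$-point of the model, along which a local equation of $\pi^{-1}(D_i)$ has valuation one. Its reduction is therefore a regular point of $\pi^{-1}(D_i)$, so it lies in the normal locus of a component $E$ of multiplicity one. That locus maps to $Y_E$. Hence $Y_E$ has an $\mathbb F_v$-point above the reduction of $x$, and the Frobenius lies in $\Omega_i$. Everywhere locally soluble fibres thus have no obstruction, and Lemma \ref{upper} applies.
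\end{proof}

\end{document}
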